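\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}

\title[Energy growth and Morse index]{Energy growth and Morse index\\ for the Allen--Cahn equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded solution of $\Delta u=u^3-u$ in $\R^3$ satisfies
$$\int_{B_R}\frac{|\nabla u|^2}{2}+\frac{(1-u^2)^2}{4}\,dx\le \big(1+\Ind(u)\big)\,\frac{2\sqrt2}{3}\,\pi R^2,$$
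where $\Ind(u)$ is the Morse index. No growth of the energy is assumed. In particular, a solution of finite index has finitely many ends, and their number is at most $1+\Ind(u)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns bounded solutions of the Allen--Cahn equation
\begin{equation}\label{AC}
\Delta u=u^3-u\qquad\text{in }\R^3,
\end{equation}
which are the critical points of the energy
$$E(u;\Omega):=\int_\Omega \frac{|\nabla u|^2}{2}+\frac{(1-u^2)^2}{4}\,dx .$$
We ask whether the second variation controls the growth of the energy.

Quadratic growth is the natural threshold for the classical rigidity arguments \cite{BCN,GG,AC,AAC}. Savin and Valdinoci \cite{SV} showed, for a wide class of translation invariant functionals, that minimizers and stable solutions are monotone once a Dirichlet-type integral over $B_R$ is $O(R^2)$. Minimizers of $E$ in $\R^3$ satisfy such a bound by comparison. When only the second variation is known the bound becomes the main difficulty, because the zero set may contain many nearly parallel layers.

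For stable solutions of \eqref{AC} this difficulty was recently overcome in \cite{CFFFS} and \cite{LLWWWW}. For solutions of finite Morse index in $\R^n$, the growth $O(R^{n-1})$ was proved by Wang and Wei \cite{WW1} when $n=2$, and by Long and Zou \cite{LZ}, building on \cite{OAI}, when $4\le n\le 9$. These results leave out dimension three, where solutions of finite index are abundant: they exist near dilations of nondegenerate embedded minimal surfaces of finite total curvature \cite{DKW}. The structure theorems available in $\R^3$, due to Florit-Simon \cite{F} and to Liu, Wang, Wei and Wu \cite{LWWW}, take quadratic growth as a hypothesis.

We show that this hypothesis always holds, with an explicit constant that is linear in the index. This gives a counterpart for \eqref{AC} of the theorem of Fischer-Colbrie \cite{FC} that a complete two-sided minimal surface of finite index in $\R^3$ has finitely many ends.

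The argument has two parts. First we show that, far from the origin, all the layers of a solution of finite index are graphs over one plane. If there were infinitely many, a derivative of $u$ would have a nodal domain of quadratic growth on which stability fails. Then we count the layers with the Dirac operator $D+\sqrt2\,u$, whose mass is the solution itself. Each end produces a slowly growing element of its kernel. An exact identity shows that $N$ such elements force the index to be at least $N-1$.

The results are stated in Section \ref{main} and some consequences are drawn in Section \ref{app}. Section \ref{id} contains the identity, Section \ref{inf} the analysis at infinity, and Section \ref{dir} the construction of the kernel. These are combined in Section \ref{pf}. Section \ref{ex} illustrates the method on the planar solution, and Section \ref{rem} justifies some remarks made along the way.

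\section{Main results}\label{main}

A bounded solution of \eqref{AC} is either $\pm1$ or satisfies $|u|<1$. We set
$$g(t):=\tanh(t/\sqrt2),\qquad \sigma:=\int_\R g'(t)^2\,dt=\frac{2\sqrt2}{3},$$
and we call $g(e\cdot x+t)$, with $|e|=1$, a \emph{planar solution}. Points are written $x=(y,z)\in\R^2\times\R$. The second variation at $u$ is
$$Q(\xi):=\int_{\R^3}|\nabla\xi|^2+(3u^2-1)|\xi|^2\,dx .$$

\begin{definition}
The Morse index $\Ind(u)$ is the supremum of the dimensions of the subspaces of $C^\infty_c(\R^3;\R)$ on which $Q$ is negative definite. The solution is stable in an open set $\Omega$ if $Q\ge0$ on $C_c^\infty(\Omega)$.
\end{definition}

\begin{remark}\label{basic}
If $\Ind(u)<\infty$, then $u$ is stable outside a ball. Moreover, a real subspace of compactly supported Lipschitz functions with values in $\R^k$ on which $Q$ is negative definite has dimension at most $k\Ind(u)$. See Section \ref{rem}.
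\end{remark}

Our first result is the energy estimate.

\begin{theorem}\label{T1}
Every bounded solution of \eqref{AC} satisfies
\begin{equation}\label{bound}
E(u;B_R(x))\le\big(1+\Ind(u)\big)\,\sigma\pi R^2\qquad\text{for all }x\in\R^3,\ R>0 .
\end{equation}
\end{theorem}

It follows from a description of the solution at infinity.

\begin{theorem}\label{T2}
Let $u$ be a nonconstant bounded solution of \eqref{AC} of finite index. After a rotation, the set $\{u=0\}$ coincides outside a compact set with the union of finitely many graphs $z=h_k(y)$, $h_1<\dots<h_N$, defined for large $|y|$, and
\begin{equation}\label{decay}
|\nabla h_k|+|y|\,|\nabla^2h_k|\le C|y|^{-3/4}.
\end{equation}
Furthermore
\begin{equation}\label{dens}
\lim_{R\to\infty}R^{-2}E(u;B_R)=N\sigma\pi
\end{equation}
and
\begin{equation}\label{ends}
N\le 1+\Ind(u).
\end{equation}
\end{theorem}

We call these graphs the \emph{ends} of $u$.

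\begin{remark}
Equality holds in \eqref{ends}, and asymptotically in \eqref{bound}, for the planar solutions. It also holds for the solutions near a large catenoid constructed in \cite{DKW}, which have two ends and index one. We do not know whether equality occurs for every $N$.
\end{remark}

\begin{remark}
Under the assumption $E(u;B_R)\le CR^2$, the ends were described in \cite{F}, and their number was bounded in terms of the index in \cite{LWWW}. We know the latter work only from the account in \cite[Section 1.4]{CFFFS}. We therefore claim no priority for \eqref{ends} within the class of solutions with quadratic growth; the assertion here is that it holds for all solutions.

The use of solutions of a first order system as test functions is modelled on the index estimates for minimal surfaces of Ros \cite{Ros} and Chodosh and Maximo \cite{CM}, which use harmonic forms. Dirac operators whose mass changes sign across a wall go back to Jackiw and Rebbi \cite{JR}; see also \cite{Ca}.
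\end{remark}

\begin{remark}\label{general}
The theorems are proved for the quartic potential only, and not for the general functionals of \cite{SV}. The restriction comes from two results that we use as inputs in Section \ref{inf}: the classification of stable solutions and the estimates of Wang and Wei. In particular, we do not give a new proof of that classification. The identity of Section \ref{id}, on the other hand, holds for general potentials $W$, and it has the right sign whenever $\sqrt W$ is concave. See Section \ref{rem}.
\end{remark}

\section{Applications}\label{app}

\subsection{Finite index in low dimensions}
Theorem \ref{T1} fills the gap between \cite{WW1} and \cite{LZ}. Together, the three results say that a bounded solution of $\Delta u=u^3-u$ in $\R^n$ of finite index has energy $O(R^{n-1})$ whenever $2\le n\le9$. In $\R^3$, the theorems of \cite{F} and \cite{LWWW} now apply to every solution of finite index.

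\subsection{Solutions of index one}

\begin{theorem}
A bounded solution of \eqref{AC} of index one has exactly two ends.
\end{theorem}

\begin{proof}
The constants $\pm1$ are stable and $0$ has infinite index, so Theorem \ref{T2} applies and $N\le2$. By a theorem of Wang \cite{Wa}, a solution with $R^{-2}E(u;B_R)\to\sigma\pi$ is planar, hence stable. Thus $N\ne1$.
\end{proof}

Solutions of index one with quadratic growth are axially symmetric by \cite{LWWW}. By Theorem \ref{T1} the growth assumption can be dropped from this statement.

\subsection{Total curvature}
Let $\mathcal A^2:=|\nabla^2u|^2-\big|\nabla|\nabla u|\big|^2$. Where $\nabla u\neq0$ this equals $|\nabla u|^2|\nabla\nu|^2$, with $\nu=\nabla u/|\nabla u|$. Sternberg and Zumbrun \cite{SZ} showed that, for compactly supported Lipschitz $\eta$,
\begin{equation}\label{SZ}
Q(|\nabla u|\eta)=\int|\nabla u|^2|\nabla\eta|^2-\int\mathcal A^2\eta^2 .
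\end{equation}

\begin{theorem}
There is a universal constant $C$ such that every bounded solution of \eqref{AC} satisfies
$$\int_{\R^3}\mathcal A^2\,dx\le C\big(1+\Ind(u)\big)^2 .$$
\end{theorem}

\begin{proof}
Let $k=1+\Ind(u)<\infty$ and let $\mu$ be the restriction of $\mathcal A^2dx$ to a ball. By \cite[Theorem 1.1]{GNY} there are $k$ annuli $\{r_i\le|x-x_i|<R_i\}$, each of $\mu$-measure at least $c\mu(\R^3)/k$, such that the annuli $\{r_i/2\le|x-x_i|<2R_i\}$ are disjoint. Here $c>0$ is universal. Let $\eta_i$ be the standard cutoff which equals $1$ on the $i$-th annulus and vanishes outside the enlarged one. By \eqref{bound}, $\int|\nabla u|^2|\nabla\eta_i|^2\le Ck$. The $k$ functions $|\nabla u|\eta_i$ are $Q$-orthogonal, so $Q\ge0$ on one of them. Then \eqref{SZ} gives $\mu(\R^3)\le Ck^2$, and the ball is arbitrary.
\end{proof}

\section{An identity for the second variation}\label{id}

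Let $u$ solve \eqref{AC} with $|u|<1$. Let $\gamma_1,\gamma_2,\gamma_3$ be the Pauli matrices, and set $\gamma(v):=\sum v_j\gamma_j$ for $v\in\R^3$. These matrices are Hermitian and $\gamma(v)^2=|v|^2$. The operator $D:=\sum\gamma_j\partial_j$ acts on $\C^2$-valued functions, and $D^*=-D$, $D^2=\Delta$. We put
$$q:=1-u^2,\qquad m:=\sqrt2\,u,\qquad p:=\frac{\nabla m}{q},\qquad M:=\gamma(p).$$

\begin{lemma}\label{identity}
For all compactly supported Lipschitz functions $a,b:\R^3\to\C^2$,
\begin{equation}\label{ID}
Q(b)+\int q^2\Big|\nabla\frac aq\Big|^2+\int q\,|b-Ma|^2=\int|Da+mb|^2+|Db+ma|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $3u^2-1=m^2-q$, so
$$Q(b)=\int|\nabla b|^2+(m^2-q)|b|^2.$$
From \eqref{AC} we get $\Delta q=m^2q-q^2|p|^2$. Hence, integrating by parts,
$$\int q^2\Big|\nabla\frac aq\Big|^2=\int|\nabla a|^2+\frac{\Delta q}{q}|a|^2=\int|\nabla a|^2+(m^2-q|p|^2)|a|^2 .$$
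Also
$$q|b-Ma|^2=q|b|^2+q|p|^2|a|^2-2q\Real\langle b,Ma\rangle.$$
The left side of \eqref{ID} is therefore
\begin{equation}\label{both}
\int|\nabla a|^2+|\nabla b|^2+m^2\big(|a|^2+|b|^2\big)-2q\Real\langle b,Ma\rangle .
\end{equation}
On the right side we use $\int|Da|^2=\int|\nabla a|^2$, the same for $b$, and
$$\int\langle Db,ma\rangle=-\int\langle b,D(ma)\rangle=-\int\langle mb,Da\rangle-\int q\langle b,Ma\rangle .$$
This gives \eqref{both} again.
\end{proof}

We consider the complex vector space
$$\K:=\left\{\varphi\in C^\infty(\R^3;\C^2)\,:\ D\varphi+m\varphi=0,\ \ \int_{|x|>2}\frac{|\varphi|^2}{|x|^2\log^2|x|}<\infty\right\}.$$

\begin{proposition}\label{upper}
We have $\dim_\C\K\le1+\Ind(u)$.
\end{proposition}

\begin{proof}
Let $V\subset\K$ have finite dimension $d\ge2$. The antilinear isometry $\varphi\mapsto\gamma_2\bar\varphi$ anticommutes with $D$. It maps $V$ onto a space $V'$ of dimension $d$ whose elements solve $D\psi-m\psi=0$. For $(\varphi,\psi)\in V\times V'$ we set $a=\varphi-\psi$ and $b=\varphi+\psi$. Then
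\begin{equation}\label{sys}
Da+mb=0,\qquad Db+ma=0 .
\end{equation}
The Hermitian form
$$G_r(\varphi,\psi):=\int_{B_r}q^2\Big|\nabla\frac aq\Big|^2+q|b-Ma|^2$$
is nonnegative on $V\times V'$, and its kernel decreases with $r$. If a pair lies in the kernel for all $r$, then $a=q\epsilon$ and $b=qM\epsilon$ for a constant $\epsilon\in\C^2$. So we can fix $r$ and a subspace $Y\subset V\times V'$ of complex dimension $2d-2$ on which $G_r$ is positive definite.

For $T>r+2$ let $\zeta$ equal $1$ in $B_T$, equal $2-\log|x|/\log T$ in $B_{T^2}\setminus B_T$, and vanish elsewhere. Applying \eqref{ID} to $\zeta a$ and $\zeta b$ and using \eqref{sys}, we find
$$Q(\zeta b)+G_r(\varphi,\psi)\le\int|\nabla\zeta|^2\big(|a|^2+|b|^2\big)\le4\int_{|x|>T}\frac{|a|^2+|b|^2}{|x|^2\log^2|x|}.$$
The right side tends to $0$ as $T\to\infty$, uniformly on the unit sphere of $Y$. Hence, for large $T$, $Q(\zeta b)<0$ for every nonzero element of $Y$. The functions $\zeta b$ thus form a real space of dimension $4d-4$, with values in $\C^2=\R^4$, on which $Q$ is negative definite. By Remark \ref{basic}, $4d-4\le4\Ind(u)$.
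\end{proof}

\section{The zero set at infinity}\label{inf}

In this section and the next, $u$ is a nonconstant bounded solution of finite index, stable outside $\overline B_{R_0}$, and $\Sigma:=\{u=0\}$. Constants may depend on $u$. We denote by $A$ and $H$ the second fundamental form and the mean curvature of $\Sigma$.

We use two standard facts. The ratio $R^{-2}E(u;B_R(x))$ is nondecreasing in $R$ by \cite{Mo}, and
\begin{equation}\label{exp}
1-|u(x)|+|\nabla u(x)|\le Ce^{-c\dist(x,\Sigma)},
\end{equation}
see \cite[Lemma 2.2]{CFFFS}. They imply that $\Sigma$ is unbounded, since otherwise the energy would be finite and hence zero. We also use the following two theorems.

\begin{theorem}[{\cite[Theorem 1.1]{CFFFS}, \cite{LLWWWW}}]\label{stable}
A bounded stable solution of \eqref{AC} is $\pm1$ or planar.
\end{theorem}

\begin{theorem}[{\cite{WW2}, in the form of \cite[Theorem 2.3]{CFFFS}}]\label{WW}
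There are universal constants $\delta,c,C,R_*>0$ with the following property. Let $R\ge R_*$ and let $u$ be a stable solution in $B_{2R}(x_0)$ with $|u|<1$ and $u(x_0)=0$. Suppose that on each ball $B_2(x)$, $x\in B_{3R/2}(x_0)$, it differs by at most $\delta$ from some planar solution.

Then $\nabla u\ne0$ on $\Sigma\cap B_R(x_0)$, and $\Sigma\cap B_{2cR}(x_0)$ is covered by consecutive ordered graphs $\Gamma_1,\dots,\Gamma_J\subset\Sigma$ of $C$-Lipschitz functions over a disc of radius $4cR$. Moreover:
\begin{enumerate}
\item[(i)] $|A|\le CR^{-1}$ and $\|H\|_{C^{0,1/2}}\le CR^{-2}$ on each $\Gamma_j$;
\item[(ii)] $\dist(x,\Gamma_k)\ge\sqrt2\log R-C$ for $x\in\Gamma_j\cap B_{2cR}(x_0)$ and $k\ne j$;
\item[(iii)] if $d_j$ is the signed distance to the $j$-th graph (which extends over twice the radius), then for one choice of sign
$$\Big\|\pm u-\sum_{j=1}^J(-1)^{j-1}g(d_j)+\frac{1+(-1)^J}{2}\Big\|_{C^2(B_{cR}(x_0))}\le CR^{-2}.$$
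\end{enumerate}
\end{theorem}

If $|x_j|\to\infty$, every limit of $u(x_j+\cdot)$ is stable in $\R^3$. By Theorem \ref{stable} it is planar or a limit of planar solutions. Hence Theorem \ref{WW} applies, with $R=|x_0|/4$, at every $x_0\in\Sigma$ with $|x_0|$ large. From (ii), (iii) and \eqref{exp} we obtain, for large $|x|$,
\begin{equation}\label{grad}
|\nabla u(x)|\le C\big(|x|^{-2}+e^{-\sqrt2\dist(x,\Sigma)}\big).
\end{equation}

We first improve the curvature bound in (i).

\begin{lemma}\label{flat}
We have $|x|\,|A(x)|\to0$ as $|x|\to\infty$ in $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $x_j\in\Sigma$, $R_j:=|x_j|\to\infty$ and $R_j|A(x_j)|\ge c>0$. By (i) and Schauder estimates, near each point of $\R^3\setminus\{0\}$ the surfaces $\Sigma/R_j$ consist of disjoint graphs, bounded in $C^{2,1/2}$, whose mean curvatures tend to zero. We pass to a subsequence and continue the limit of the graphs through $x_j/R_j$. This gives a simply connected minimal surface $S$, immersed in $\R^3\setminus\{0\}$, which is not flat and in which every divergent path of finite length tends to the origin. By the Stability Lemma of Meeks, P\'erez and Ros \cite{MPR}, a stable minimal surface with this completeness property is flat. It is thus enough to show that $S$ is stable.

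Fix $\phi\in C^1_c(S)$, a compact disc $K\subset S$ containing its support, and an integer $n$. The disc $K$ is the $C^2$ limit of normal graphs $\Gamma_0\subset\Sigma/R_j$. Move from $\Gamma_0$ along the positive normal. Along a subsequence, either the next zero of $u(R_j\,\cdot)$ stays at a distance bounded from below, or it approaches $S$ somewhere. In the second case the strong maximum principle for minimal surfaces shows that the next zeros form a normal graph $\Gamma_1$ over $K$ which also converges to $K$. We repeat this, stopping when the first case occurs or after $n$ steps, and do the same on the negative side. The result is a family of consecutive graphs $\Gamma_k$, $-n_-\le k\le n_+$, with $n_\pm\le n$.

We return to the original scale and set $\theta_k:=1-|k|/(n+1)$. Let $\theta$ be the function on a tubular neighborhood of $R_jK$ which equals $\theta_k$ near $\Gamma_k$ and, moving away from $\Gamma_0$, passes to the next value across a band of width one at distance $\frac{\sqrt2}{2}\log R_j$ from $\Gamma_k$. After the last graph on each side the next value is $0$. If the process stopped on that side because the first case occurred, we place the last band at distance $2\log R_j$ instead.

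By (ii) and \eqref{grad}, $|\nabla u|\le CR_j^{-1}$ in the bands of the first kind, across which $\theta$ changes by $1/(n+1)$. In those of the second kind $|\nabla u|\le CR_j^{-2}$. Extend $\phi(\cdot/R_j)$ as a constant along the normals and let $\eta=\theta\phi$. Stability and \eqref{SZ} give
$$\int\mathcal A^2\eta^2\le\int|\nabla u|^2|\nabla\eta|^2 .$$
This remains true if the tubular neighborhood is only immersed, as one sees by applying it to the square root of the sum of $\eta^2$ over the preimages of a point.

Let $d_k$ be the signed distance to $\Gamma_k$. For fixed $T$, (ii) and (iii) give $u=\pm g(d_k)+O(R_j^{-2})$ in $C^2$ on $\{|d_k|\le T\}$. There
$$\mathcal A^2=g'(d_k)^2|\nabla^2d_k|^2+O(R_j^{-3}).$$
The rest of the support is controlled by \eqref{grad}. Letting $j\to\infty$ and then $T\to\infty$, we obtain
$$\sigma\sum_k\theta_k^2\int_S\big(|A_S|^2\phi^2-|\nabla\phi|^2\big)\le\frac Cn\int_S\phi^2,$$
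with $C$ independent of $n$. Since $\sum\theta_k^2\ge1$ and $n$ is arbitrary, $S$ is stable.
\end{proof}

\begin{lemma}\label{par}
\emph{(a)} For every $\delta>0$ and all large $R$, the normals at any two points of $\Sigma\cap\{\delta R\le|x|\le R/\delta\}$ agree, up to sign, within $\delta$.

\emph{(b)} Let $R$ be large and suppose that $|\nu\times e_3|\le1/100$ on $\Sigma\cap\{R/10\le|x|\le10R\}$. Then each point of $\Sigma$ with $|y|=R$ and $|z|\le R$ lies on a closed curve in $\Sigma$ which is a graph over the circle $\{|y|=R\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{flat}, the sheets of $\Sigma/R$ converge locally in $\R^3\setminus\{0\}$ to planes. Two such planes cannot cross, because $\Sigma$ is embedded. This proves (a).

For (b), fix $y_0$ on the circle and consider the finitely many heights $z\in[-2R,2R]$ with $(y_0,z)\in\Sigma$. Following $\Sigma$ once around the circle defines a strictly increasing map $\tau$ on these heights, with $|\tau(z)-z|\le R/10$. If $|z|\ge R/2$, the sheet through $(y_0,z)$ extends to a graph over the whole disc, so $\tau(z)=z$. If $\tau(z)\neq z$ for some other $z$, the iterates of $z$ are strictly monotone and must reach such a fixed point. This contradicts the injectivity of $\tau$.
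\end{proof}

\begin{lemma}\label{rate}
We have $|A(x)|\le C|x|^{-7/4}$ for $x\in\Sigma$ with $|x|$ large.
\end{lemma}

\begin{proof}
Suppose not. For $\varepsilon>0$ we maximize
$$\frac{|x||A(x)|}{|x|^{-3/4}+\varepsilon|x|^{3/4}}$$
over the part of $\Sigma$ outside a fixed large ball. The maximum is attained at a point $x_\varepsilon$, and it tends to infinity as $\varepsilon\to0$. Put $R=|x_\varepsilon|$ and $\kappa=R|A(x_\varepsilon)|$. Then $R\to\infty$, $\kappa\to0$, $\kappa R^{3/4}\to\infty$, and
\begin{equation}\label{three}
|x||A(x)|\le\kappa\max\big\{(|x|/R)^{3/4},(R/|x|)^{3/4}\big\}.
\end{equation}
Along a subsequence, the sheet of $\Sigma/R$ through $x_\varepsilon/R$ converges to a plane $\Pi$. Over any compact subset of $\Pi\setminus\{0\}$ it is eventually the graph of a single valued function $h\to0$; when $0\in\Pi$ this uses Lemma \ref{par}(b).

By (i) and interpolation, the mean curvature of this graph is $O(R^{-7/8})=o(\kappa)$ in $C^{0,1/8}$. Let $l$ be the first order Taylor polynomial of $h$ at the base point. By \eqref{three} and Schauder estimates, $(h-l)/\kappa$ converges in $C^2_{\rm loc}$ to a harmonic function $\hat h$ with
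$$\nabla^2\hat h\not\equiv0,\qquad|\nabla^2\hat h|\le C\max\{|x|^{-1/4},|x|^{-7/4}\}.$$
It is defined on $\Pi\setminus\{0\}$. In a complex coordinate $w$ on $\Pi$, the function $\partial_w^2\hat h$ is holomorphic and tends to zero at infinity. If $0\notin\Pi$ it vanishes. If $0\in\Pi$ it is a multiple of $1/w$, and its residue is zero because $\partial_w\hat h$ is single valued. In both cases we have a contradiction.
\end{proof}

\begin{proposition}\label{graphs}
After a rotation, $\Sigma$ coincides outside a compact set with finitely many graphs $h_1<\dots<h_N$ satisfying \eqref{decay}. After possibly replacing $u$ by $-u$ we have, for large $|y|$,
\begin{equation}\label{sep}
h_{k+1}(y)-h_k(y)\ge\sqrt2\log|y|-C
\end{equation}
and
\begin{equation}\label{prof}
\Big|u(x)-\sum_{k=1}^N(-1)^{k-1}g\big(z-h_k(y)\big)+\frac{1+(-1)^N}{2}\Big|\le C|x|^{-3/2}.
\end{equation}
\end{proposition}

\begin{proof}
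Take $x\in\Sigma$ with $|x|$ large and a unit speed geodesic $\alpha$ of $\Sigma$ with $\alpha(0)=x$ and $\alpha'(0)\cdot x\ge0$. Since $(|\alpha|^2)''\ge2-2|\alpha||A|\ge1$, we have $|\alpha(t)|^2\ge|x|^2+t^2/2$. By Lemma \ref{rate}, $\nu$ has a limit along $\alpha$ which differs from $\nu(x)$ by at most $C|x|^{-3/4}$. By Lemma \ref{par}(a) all these limits agree up to sign. After a rotation,
$$|\nu\times e_3|\le C|x|^{-3/4}\qquad\text{on }\Sigma\text{, for large }|x|.$$

Fix $R_1>10R_0$ so large that $|\nu\times e_3|\le1/100$ on $\Sigma\setminus B_{R_1/10}$. Every point of $\Sigma$ with $|y|\le R_1$ and $|z|\ge R_1$ then lies on a graph over all of $\R^2$ which is contained in $\Sigma$ and avoids $B_{R_1/2}$. The projection of $\Sigma\cap\{|y|\ge R_1\}$ to the plane is a covering of $\{|y|\geq R_1\}$. By the last observation and Lemma \ref{par}(b), each of its components is a graph.

Suppose that there are infinitely many components. Then we can find three consecutive entire graphs in $\Sigma$ such that the closed region between the outer two is disjoint from $\overline B_{R_0}$ and contains no other zeros. The derivative $u_z$ does not vanish on these graphs and its sign alternates. Hence the component $\Omega$ of $\{u_z\ne0\}$ containing the middle graph lies between the other two.

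Let $\xi:=|u_z|\chi_\Omega$. By \eqref{exp}, $\int_{\{|y|<T\}}\xi^2\le CT^2$. If $\zeta(y)$ is the logarithmic cutoff between the radii $T$ and $T^2$, the linearized equation for $u_z$ gives
$$Q(\zeta\xi)=\int\xi^2|\nabla\zeta|^2\le\frac{C}{\log T}.$$
Since $Q\ge0$ outside $\overline B_{R_0}$, the Cauchy--Schwarz inequality for $Q$ shows, as $T\to\infty$, that $\Delta\xi=(3u^2-1)\xi$ weakly in $\R^3\setminus\overline B_{R_0}$. But $\xi\ge0$ vanishes on the outer graphs and not on the middle one, against the strong maximum principle.

So there are finitely many graphs, the rest of $\Sigma$ is bounded, and \eqref{decay} holds. In particular $|h_k|\le C|y|^{1/4}$. Estimate \eqref{sep} is (ii). For large $x_0\in\Sigma$ the graphs of Theorem \ref{WW} are exactly our $N$ graphs. By \eqref{decay}, in the ball of (iii) we have $d_k=(z-h_k)(1+O(|y|^{-3/2}))$, and so $|g(d_k)-g(z-h_k)|\le C|y|^{-3/2}$. This gives \eqref{prof} when $\dist(x,\Sigma)$ is less than a small multiple of $|x|$. At the other points \eqref{prof} follows from \eqref{exp}.
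\end{proof}

\section{Solutions of the Dirac equation}\label{dir}

We now show that each end contributes one dimension to $\K$. Let $R\ge3$ be a large parameter and set
$$\rho:=R+|y|,\qquad \ell:=\sqrt2\log\rho,\qquad q_0:=1-g^2 .$$
Constants denoted by $C$ are independent of $R$. If $v$ has mean zero on the disc $\{|y|<R\}$, the Poincar\'e and Hardy inequalities in the plane give
\begin{equation}\label{hardy}
R^{-1}\|v\|_{L^2(\{|y|<R\})}+\Big\|\frac{v}{\rho\log\rho}\Big\|_{L^2(\R^2)}\le C\|\nabla v\|_{L^2(\R^2)} .
\end{equation}

We start with a single flat wall, in coordinates $(y,s)\in\R^2\times\R$. For $\varepsilon=\pm1$ let $\mathbf e_\varepsilon\in\C^2$ be a unit vector with $\gamma_3\mathbf e_\varepsilon=\varepsilon\mathbf e_\varepsilon$, and let
$$D_\varepsilon:=D+\varepsilon\sqrt2\,g(s).$$
Since $q_0'=-\sqrt2\,gq_0$, we have $D_\varepsilon(q_0\mathbf e_\varepsilon)=0$.

\begin{lemma}\label{model}
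There is a linear map $T_\varepsilon$ on $L^2(\R^3;\C^2)$ with $D_\varepsilon T_\varepsilon F=F$ and
$$T_\varepsilon F=v(y)q_0(s)\mathbf e_\varepsilon+\psi^\perp,\qquad\|\nabla v\|_{L^2(\R^2)}+\|\psi^\perp\|_{H^1(\R^3)}\le C\|F\|_{L^2},$$
where $v$ has mean zero on $\{|y|<R\}$.
\end{lemma}

\begin{proof}
Let $B:=\gamma_3\partial_s+\varepsilon\sqrt2\,g$. As $\gamma_3$ anticommutes with $\gamma_1$ and $\gamma_2$,
\begin{equation}\label{split}
D_\varepsilon^*D_\varepsilon=-\Delta_y+B^*B,\qquad D_\varepsilon D_\varepsilon^*=-\Delta_y+BB^* .
\end{equation}
On multiples of $\mathbf e_\varepsilon$ the operator $B^*B$ acts as $-\partial_s^2+3g^2-1$, which is nonnegative, has kernel spanned by $q_0$, and has essential spectrum $[2,\infty)$. On multiples of $\mathbf e_{-\varepsilon}$ it acts as $-\partial_s^2+1+g^2$. Therefore $\|B\psi\|_{L^2(\R)}\ge c\|\psi\|_{H^1(\R)}$ whenever $\psi$ is orthogonal to $q_0\mathbf e_\varepsilon$.

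Take the Fourier transform in $y$. By \eqref{split}, at a frequency $k\ne0$ both $D_\varepsilon$ and its adjoint are bounded below by $|k|$, so $D_\varepsilon$ is invertible there. If the transform of $F$ vanishes near $k=0$, we thus obtain a solution $\psi\in H^1$ of $D_\varepsilon\psi=F$. Write $\psi=vq_0\mathbf e_\varepsilon+\psi^\perp$, with $\psi^\perp(y,\cdot)$ orthogonal to $q_0\mathbf e_\varepsilon$. The estimate follows from \eqref{split}. Subtracting from $v$ its mean on the disc does not change $D_\varepsilon\psi$. Such $F$ are dense, and by \eqref{hardy} the map extends to all of $L^2$.
\end{proof}

\begin{proposition}\label{lower}
If $u$ has $N$ ends, then $\dim_\C\K\ge N$.
\end{proposition}

\begin{proof}
We take $u$ as in Proposition \ref{graphs}. The dimension of $\K$ is unchanged by rotations and by $u\mapsto-u$, the latter through $\varphi\mapsto\gamma_2\bar\varphi$.

\smallskip
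\emph{Step 1: a reference mass.} Let $\chi(y)$ be a standard cutoff, equal to $0$ for $|y|\le R$ and to $1$ for $|y|\ge2R$. We fill in the ends by setting
$$\tilde h_k:=\chi h_k+(1-\chi)h_k(Re_1).$$
By \eqref{decay} and \eqref{sep}, on all of $\R^2$,
\begin{equation}\label{tilde}
|\nabla\tilde h_k|+\rho|\nabla^2\tilde h_k|\le C\rho^{-3/4},\qquad\tilde h_{k+1}-\tilde h_k\ge\ell-C .
\end{equation}
Let $s_k:=z-\tilde h_k(y)$, $\varepsilon_k:=(-1)^{k-1}$, and
$$\tilde m:=\sqrt2\Big(\sum_{k=1}^N\varepsilon_kg(s_k)-\frac{1+(-1)^N}{2}\Big).$$
Since $e^{-\sqrt2\ell}=\rho^{-2}$, we have
\begin{equation}\label{near}
|\tilde m-\varepsilon_k\sqrt2\,g(s_k)|\le C\rho^{-2}e^{\sqrt2|s_k|}\qquad\text{where }|s_k|\le\tfrac34\ell,
\end{equation}
and
\begin{equation}\label{away}
\big||\tilde m|-\sqrt2\big|\le C\rho^{-1/4}\qquad\text{where }|s_k|\ge\tfrac18\ell\text{ for all }k .
\end{equation}

Let $X$ be the Banach space of $\C^2$-valued functions with
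$$\|\psi\|_X:=\Big\|\frac{|\psi|+|\nabla\psi|}{\rho\log\rho}\Big\|_{L^2(\R^3)}<\infty .$$
By elliptic regularity, any $\psi\in X$ with $D\psi+m\psi=0$ belongs to $\K$. By \eqref{prof} and \eqref{exp}, $m-\tilde m=O(|x|^{-3/2})$ at infinity. Thus $(m-\tilde m)\rho\log\rho\to0$, and Rellich's theorem shows that
\begin{equation}\label{cpt}
\text{multiplication by $m-\tilde m$ is compact from $X$ to $L^2$.}
\end{equation}

\smallskip
\emph{Step 2: transplanting the flat model.} Let $n_k:=(-\nabla\tilde h_k,1)$. Choose $U_k(y)\in SU(2)$, depending smoothly on $n_k$ and equal to the identity when $n_k=e_3$, such that
$$U_k^*\gamma(n_k)U_k=|n_k|\gamma_3 .$$
The map $(L_k\psi)(x):=U_k(y)\psi(y,s_k)$ is an isometry of $L^2$, and
$$U_k^*D(L_k\psi)=|n_k|\gamma_3\partial_s\psi+\sum_{j=1}^2\Big(U_k^*\gamma_jU_k\,\partial_j\psi+U_k^*\gamma_j(\partial_jU_k)\psi\Big),$$
with $\psi$ and its derivatives evaluated at $(y,s_k)$. By \eqref{tilde},
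\begin{equation}\label{comm}
|DL_k\psi-L_kD\psi|\le C\big(\rho^{-3/4}|\nabla_y\psi|+\rho^{-3/2}|\partial_s\psi|+\rho^{-7/4}|\psi|\big).
\end{equation}

Let $\theta_k$ be a cutoff function of $s_k/\ell$ which equals $1$ for $|s_k|\le\frac58\ell$ and $0$ for $|s_k|\ge\frac34\ell$. Then $|\nabla\theta_k|\le C/\log R$, and $q_0(s_k)\le C\rho^{-5/4}$ where $\nabla\theta_k\ne0$. On the support of $\theta_k$, the right side of \eqref{near} is at most $C\rho^{-1/2}$, and its product with $q_0(s_k)$ is at most $C\rho^{-2}$. Together with \eqref{comm}, this shows that for $\psi=vq_0\mathbf e_{\varepsilon_k}+\psi^\perp$,
\begin{multline*}
\big|(D+\tilde m)(\theta_kL_k\psi)-\theta_kL_kD_{\varepsilon_k}\psi\big|\\
\le\frac{C}{\log R}\big(|\psi^\perp|+|\nabla\psi^\perp|+q_0|\nabla v|\big)+C\rho^{-5/4}|v|\,\chi_{\{|s_k|\le\ell\}} .
\end{multline*}
Hence the $L^2$ norm of the left side is at most
\begin{equation}\label{err}
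\frac{C}{\log R}\Big(\|\psi^\perp\|_{H^1}+\|\nabla v\|_{L^2(\R^2)}+\Big\|\frac v{\rho\log\rho}\Big\|_{L^2(\R^2)}\Big).
\end{equation}

\smallskip
\emph{Step 3: an approximate inverse.} Given $F\in L^2(\R^3;\C^2)$, let $F_k$ be its restriction to $\{|s_k|\le\ell/4\}$. For large $R$ these sets are disjoint. Let $F_\pm$ be the restriction of $F$ to the part of their complement where $\pm\tilde m>0$.

The operators $D\pm\sqrt2$ are isomorphisms from $H^1$ to $L^2$, since their product is $\Delta-2$. Let $\psi_\pm:=(D\pm\sqrt2)^{-1}F_\pm$. Choose cutoffs $\theta_\pm$ with $|\nabla\theta_\pm|\le C/\log R$, equal to $1$ on the region defining $F_\pm$, and supported where $\pm\tilde m>0$ and all $|s_k|\ge\ell/8$. By \eqref{away},
\begin{equation}\label{err2}
\|(D+\tilde m)(\theta_\pm\psi_\pm)-F_\pm\|_{L^2}\le\frac{C}{\log R}\|F\|_{L^2}.
\end{equation}
For $F\in L^2$ and $c\in\C^N$ we define
$$P(F,c):=\theta_+\psi_++\theta_-\psi_-+\sum_{k=1}^N\theta_kL_k\Big(T_{\varepsilon_k}L_k^{-1}F_k+c_kq_0\mathbf e_{\varepsilon_k}\Big).$$
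Note that $\|1/(\rho\log\rho)\|_{L^2(\R^2)}\le C$. By Lemma \ref{model} and \eqref{hardy}, $P$ is bounded from $L^2\oplus\C^N$ to $X$. By \eqref{err} and \eqref{err2},
\begin{equation}\label{para}
(D+\tilde m)P(F,c)=F+Z(F,c),\qquad\|Z(F,c)\|_{L^2}\le\frac{C}{\log R}\big(\|F\|_{L^2}+|c|\big).
\end{equation}

We claim that $P$ is injective for large $R$. If $P(F,c)=0$, then \eqref{para} gives $\|F\|_{L^2}\le C|c|/\log R$. On the slab $\{|s_k|\le1\}$ only the $k$-th term of $P(0,c)$ is present. So, using \eqref{hardy} in the last step,
$$R|c|\le C\|P(0,c)\|_{L^2(\{|y|<R\})}=C\|P(F,0)\|_{L^2(\{|y|<R\})}\le CR\|F\|_{L^2}.$$
For large $R$ the two inequalities force $c=0$ and $F=0$.

\smallskip
\emph{Step 4: conclusion.} Fix $R$ so large that $P$ is injective and $F\mapsto F+Z(F,0)$ is invertible on $L^2$. We have
$$(D+m)P(F,c)=\big(F+Z(F,0)\big)+Z(0,c)+(m-\tilde m)P(F,c).$$
The last two terms are compact, by \eqref{cpt}. Hence $(D+m)P:L^2\oplus\C^N\to L^2$ is a Fredholm operator of index $N$, and its kernel has dimension at least $N$. The map $P$ sends this kernel injectively into $\K$.
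\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{pf}

\begin{proof}[Proof of Theorem \ref{T2}]
The graphs and \eqref{decay} are provided by Proposition \ref{graphs}. By \eqref{sep}, \eqref{prof} and elliptic estimates, the translates of $u$ along each end converge in $C^1_{\rm loc}$ to $\pm g(z)$, whose energy per unit area is $\sigma$. By \eqref{exp}, the energy in $B_R$ at distance more than $T$ from $\Sigma$ is at most $Ce^{-cT}R^2$ for large $R$. Letting $R\to\infty$ and then $T\to\infty$ gives \eqref{dens}. Finally, Propositions \ref{lower} and \ref{upper} give
\[N\le\dim_\C\K\le1+\Ind(u).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
There is nothing to prove if the index is infinite, which is the case for $u\equiv0$, or if $u\equiv\pm1$. Otherwise Theorem \ref{T2} applies. The limit in \eqref{dens} does not depend on the center of the balls. Since $R^{-2}E(u;B_R(x))$ is nondecreasing in $R$, it is at most $N\sigma\pi$, and \eqref{ends} gives \eqref{bound}.
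\end{proof}

\section{A one-dimensional example}\label{ex}

The term $1$ in Proposition \ref{upper} comes from the translations. For any solution and any $\epsilon\in\C^2$, the pair
$$a=q\epsilon,\qquad b=qM\epsilon=\sqrt2\,\gamma(\nabla u)\epsilon$$
solves \eqref{sys}, because $\nabla q=-\sqrt2\,m\nabla u$ and $\sqrt2\,\Delta u=-mq$. Hence
$$\varphi_\epsilon:=q(1+M)\epsilon$$
solves $D\varphi+m\varphi=0$, and it belongs to $\K$ if the energy grows quadratically.

For $u=g(z)$ we have $M=\gamma_3$. The functions $\varphi_\epsilon$ span the line through $q_0\mathbf e_1$, and this is all of $\K$ by Proposition \ref{upper}. The pairs used in that proposition give $b=q_0\epsilon'$ with $\epsilon'\in\C^2$. These are Jacobi fields, and they produce no negative direction.

Conversely, let $u$ be any solution with $|u|<1$ and quadratic growth. If $\varphi_\epsilon\equiv0$ for some $\epsilon\ne0$, then $\gamma(p)\epsilon=-\epsilon$. This forces $p$ to be a constant unit vector, and then $u$ is planar. So a nonplanar $u$ has $\dim_\C\K\ge2$, and it is unstable by Proposition \ref{upper}. This recovers, for \eqref{AC}, the rigidity of stable solutions under quadratic growth from \cite{AC,SV}.

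\section{Proofs of some remarks}\label{rem}

\begin{proof}[Proof of Remark \ref{basic}]
If $u$ were unstable outside every ball, there would be infinitely many test functions with disjoint supports and $Q<0$, and the index would be infinite.

For the second statement let $V\subset C_c^\infty(\R^3;\R)$ have dimension $\Ind(u)$, with $Q$ negative definite on $V$. By maximality and density, $Q\ge0$ on the compactly supported Lipschitz functions that are $Q$-orthogonal to $V$. A space of $\R^k$-valued functions of dimension larger than $k\Ind(u)$ contains a nonzero element all of whose components are $Q$-orthogonal to $V$. On this element $Q\ge0$.
\end{proof}

\begin{proof}[Proof of Remark \ref{general}]
Let $\Delta u=W'(u)$, where $W=\omega^2/2$ and $\omega$ is positive and $C^2$ on the range of $u$. Set
$$m=-\omega'(u),\qquad\kappa=-\omega(u)\omega''(u),\qquad p=\nabla u/\omega(u).$$
Then
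$$W''(u)=m^2-\kappa,\qquad\nabla m=\kappa p,\qquad\Delta\big(\omega(u)\big)=(m^2-\kappa|p|^2)\,\omega(u).$$
These are the only relations used in Lemma \ref{identity}. Thus \eqref{ID} holds with $\omega(u)$ in place of $q$ in the second term and $\kappa$ in place of $q$ in the third. The latter term is nonnegative when $\omega$ is concave.
\end{proof}

\begin{thebibliography}{LLWWWW}

\bibitem[AAC]{AAC} G. Alberti, L. Ambrosio, X. Cabr\'e, \emph{On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property}, Acta Appl. Math. 65 (2001), 9--33.

\bibitem[AC]{AC} L. Ambrosio, X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000), 725--739.

\bibitem[BCN]{BCN} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 69--94.

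\bibitem[Ca]{Ca} C. Callias, \emph{Axial anomalies and index theorems on open spaces}, Comm. Math. Phys. 62 (1978), 213--234.

\bibitem[CFFFS]{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem[CM]{CM} O. Chodosh, D. Maximo, \emph{On the topology and index of minimal surfaces II}, J. Differential Geom. 123 (2023), 431--459.

\bibitem[DKW]{DKW} M. del Pino, M. Kowalczyk, J. Wei, \emph{Entire solutions of the Allen--Cahn equation and complete embedded minimal surfaces of finite total curvature in $\R^3$}, J. Differential Geom. 93 (2013), 67--131.

\bibitem[FC]{FC} D. Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three manifolds}, Invent. Math. 82 (1985), 121--132.

\bibitem[F]{F} E. Florit-Simon, \emph{Phase transitions with bounded index: Parallels to De Giorgi's conjecture}, arXiv:2602.03136.

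\bibitem[GG]{GG} N. Ghoussoub, C. Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998), 481--491.

\bibitem[GNY]{GNY} A. Grigor'yan, Y. Netrusov, S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX (2004), 147--217.

\bibitem[JR]{JR} R. Jackiw, C. Rebbi, \emph{Solitons with fermion number $1/2$}, Phys. Rev. D 13 (1976), 3398--3409.

\bibitem[LLWWWW]{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem[LWWW]{LWWW} Liu, Wang, Wei, Wu, 2026, as reported in \cite[Section 1.4]{CFFFS}.

\bibitem[LZ]{LZ} Z. Long, W. Zou, \emph{On the Allen--Cahn equation}, arXiv:2610.28080.

\bibitem[MPR]{MPR} W. H. Meeks III, J. P\'erez, A. Ros, \emph{Local removable singularity theorems for minimal laminations}, J. Differential Geom. 103 (2016), 319--362.

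\bibitem[Mo]{Mo} L. Modica, \emph{Monotonicity of the energy for entire solutions of semilinear elliptic equations}, in Partial Differential Equations and the Calculus of Variations, Vol. II, Birkh\"auser, 1989, 843--850.

\bibitem[O]{OAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, 2026.

\bibitem[R]{Ros} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. 74 (2006), 69--92.

\bibitem[SV]{SV} O. Savin, E. Valdinoci, \emph{Some monotonicity results for minimizers in the calculus of variations}, J. Funct. Anal. 264 (2013), 2469--2496.

\bibitem[SZ]{SZ} P. Sternberg, K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998), 375--400.

\bibitem[W]{Wa} K. Wang, \emph{A new proof of Savin's theorem on Allen--Cahn equations}, J. Eur. Math. Soc. 19 (2017), 2997--3051.

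\bibitem[WW1]{WW1} K. Wang, J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.

\bibitem[WW2]{WW2} K. Wang, J. Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019), 106856.

\end{thebibliography}

\end{document}
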